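\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb C\mathbb P^1}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb C)}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\baselineskip=15.5pt

\title[Flat bundles and curves in Ghys manifolds]{On pairs of flat bundles and
holomorphic curves in Ghys manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two flat $\SL$--bundles over a closed oriented surface of genus
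$g\geq 2$. If both monodromy representations are non-elementary, we show that
the two bundles are holomorphically isomorphic for a set of complex structures
which is Zariski dense in the moduli space of curves. The construction applies
to the Ghys manifolds $M(u,\Gamma)$, the compact quotients of $\SL$ by a lattice
$\Gamma$ acting on the left through the inclusion and on the right through a
homomorphism $u$. Each of them contains compact curves of genus at least two:
\begin{enumerate}
\item if $u(\Gamma)$ is Zariski dense, there are infinitely many rigid immersed
curves of every genus $g\geq 2$;
\item otherwise, a curve of genus between $2$ and $9$ passes through every point.
\end{enumerate}
For trivial $u$, the existence of curves of genus at least two was a question of
Huckleberry--Winkelmann and Ghys, recently answered by Lin and Markovi\'c.
\end{abstract}

\maketitle

\tableofcontents

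\section{Introduction}

A representation of the fundamental group of a closed surface produces a
holomorphic vector bundle for each complex structure on the surface. The way this
bundle moves with the complex structure is the subject of isomonodromic
deformations. In rank two it also governs the compact curves in a well known
family of non-K\"ahler threefolds.

We begin with the setting of \cite{Gh} and the earlier results. Let
$\Gamma\subset\SL$ be a cocompact lattice, and let $u:\Gamma\longrightarrow\SL$
be a homomorphism such that the action
\begin{equation}\label{action}
\gamma\cdot A\,=\,\gamma\, A\,u(\gamma)^{-1}
\end{equation}
of $\Gamma$ on $\SL$ is free and properly discontinuous. The quotient
$M(u,\Gamma)$ is a compact complex threefold, called a \emph{Ghys manifold}. Ghys
proved that every $u$ close to the trivial homomorphism has this property, and
that all small deformations of $\Gamma\backslash\SL$ arise in this way.

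Huckleberry and Winkelmann \cite{HW}, and Ghys \cite{Gh}, asked whether
$\Gamma\backslash\SL$ contains compact curves of genus at least two. Such a curve
amounts to a holomorphic connection on the trivial bundle with monodromy in
$\Gamma$. The monodromy map for these connections was studied in \cite{CDHL} and
\cite{BD}. The first curves were found in \cite{BDHH}, for special lattices. Lin
and Markovi\'c \cite{LM} then proved that every discrete faithful surface group
representation is the monodromy of such a connection. They deduced that every
$\Gamma\backslash\SL$ contains curves, of large genus depending on $\Gamma$.

These results concern the trivial homomorphism $u$. Here we answer the question
for all Ghys manifolds, where to our knowledge it was open. The trivial bundle
now has to be replaced by a second flat bundle, so that both bundles move with
the complex structure.

Let $S$ be a closed oriented surface of genus $g\geq 2$, and put $\Pi=\pi_1(S)$.
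An element of $\SL$ is \emph{loxodromic} if its trace is not in $[-2,2]$. A
representation is \emph{non-elementary} if its image contains two loxodromic
elements with no common eigenvector. The main result is the following (see Theorem
\ref{main}).

\begin{theorem}\label{thmA}
Let $\rho_1,\rho_2:\Pi\longrightarrow\SL$ be any two non-elementary
representations. There are marked Riemann surfaces on which the flat bundles of
$\rho_1$ and $\rho_2$ are holomorphically isomorphic, and they form a Zariski
dense subset of the moduli space $\mathcal M_g$.
\end{theorem}

For Ghys manifolds we obtain the following (see Section \ref{ghys}).

\begin{theorem}\label{thmB}
Every Ghys manifold $M=M(u,\Gamma)$ contains infinitely many irreducible compact
curves of geometric genus at least two. More precisely:
\begin{enumerate}
\item Assume that $u(\Gamma)$ is Zariski dense in $\SL$, and let $g\geq 2$. For a
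Zariski dense set of $X\in\mathcal M_g$ there is a generically injective
holomorphic immersion $X\longrightarrow M$ whose normal bundle has no nonzero
holomorphic section.

\item If $u(\Gamma)$ is not Zariski dense, then every point of $M$ lies on an
irreducible compact curve whose geometric genus is between $2$ and $9$.

\item Let $f:S\longrightarrow M$ be a continuous map such that
$f_*:\Pi\longrightarrow\Gamma$ and $u\circ f_*$ are non-elementary. Then $f$ is
homotopic to a holomorphic map for infinitely many non-isomorphic complex
structures on $S$.
\end{enumerate}
\end{theorem}

Some hypothesis is needed in Theorem \ref{thmA}, because non-conjugate unitary
representations never give isomorphic bundles \cite{NS}. Rank two is the critical
case: the moduli spaces of curves and of $\SL$--bundles on a curve both have
dimension $3g-3$. Theorem \ref{thmA} does not include the trivial representation,
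so it does not contain the theorem of \cite{LM}. For trivial $u$, the curves in
Theorem \ref{thmB}(2) have genus bounded independently of $\Gamma$, but the maps
that we construct are not $\pi_1$--injective, whereas those of \cite{LM} are.

The proofs produce transversal intersections of two isomonodromic families near a
maximally degenerate curve. There are three ingredients:
\begin{itemize}
\item on a three-punctured sphere, any two irreducible logarithmic connections of
the type considered below have the same underlying quasi-parabolic bundle;
\item across a neck $zz'=t$, the two resulting isomorphisms can be matched when
$t^\beta$ and $t^{1-\beta}$ are small and $t^\alpha$ has the right value, where
$\alpha$ and $\beta$ are the difference and the sum of the two local exponents;
\item the exponents can be chosen so that these conditions hold along a sequence
of $t$ spiralling to $0$.
\end{itemize}
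The description of degenerating isomonodromic families by hypergeometric systems
goes back to Jimbo \cite{Ji}, and spiral domains of the above kind are used for
Painlev\'e VI in \cite{Gu}. The strategy of realizing a representation pants by
pants is that of Gallo, Kapovich and Marden \cite{GKM}, whose decomposition
theorem we use.

Sections \ref{pants} and \ref{plumb} contain the analysis. The first treats a pair
of pants, and the second proves a gluing criterion, Proposition \ref{glue}.
Section \ref{pairs} proves Theorem \ref{thmA} by combining this criterion with
Lemma \ref{separate}, on traces of simple curves, and Lemma \ref{sign}, on pairs
which differ by a sign character. Theorem \ref{thmB} is deduced in Section
\ref{ghys}.

\section{Logarithmic connections on a pair of pants}\label{pants}

Put $D=\{0,1,\infty\}\subset\CP$. For $p\in D$ fix a M\"obius coordinate $z_p$
vanishing at $p$, in such a way that the three discs $|z_p|\leq 2$ are disjoint.
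Our model pair of pants is
$$
P\,=\,\CP\setminus\bigcup_{p\in D}\{|z_p|<1\}.
$$
All local systems of rank two will carry a flat volume form. A local system
$\mathbb V$ on $P$ extends uniquely to $\CP\setminus D$.

A \emph{framing} of $\mathbb V$ at $p$, with \emph{exponent} $\theta\in\C$, is a
unimodular basis $(\be,\bff)$ of the fiber at $z_p=1$ such that counterclockwise
continuation around $|z_p|=1$ multiplies $\be$ by $e^{2\pi i\theta}$ and $\bff$
by $e^{-2\pi i\theta}$. We normalize $\log z_p$ to vanish at $z_p=1$. Then
\begin{equation}\label{frame}
(z_p^{-\theta}\be,\ z_p^{\theta}\bff)
\end{equation}
is a single valued holomorphic frame of $\mathbb V\otimes\mathcal O$ on the
punctured disc. Given framings at the three points, these frames extend
$\mathbb V\otimes\mathcal O$ to a bundle $\overline E$ on $\CP$ with trivial
determinant. The flat connection is logarithmic on $\overline E$, and its
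residues are diagonal in the frames \eqref{frame}. Let
$\ell_p\subset\overline E_p$ be the line spanned by the second vector in
\eqref{frame}.

\begin{lemma}\label{trivial}
If $\mathbb V$ is irreducible, then $\overline E$ is trivial, and the three lines
$\ell_p$ are distinct in a trivialization of $\overline E$.
\end{lemma}

\begin{proof}
The second fundamental form of a line subbundle $L\subset\overline E$ is a
section of $\Hom(L,\overline E/L)\otimes K_{\CP}(D)$, which has degree
$1-2\deg L$. It is nonzero by irreducibility. So $\deg L\leq 0$ for all $L$, and
$\overline E$ is trivial. If $\deg L=0$, this section has only one zero. It
vanishes at each $p$ with $L_p=\ell_p$, because the residue preserves $\ell_p$.
\end{proof}

Now take two irreducible framed local systems $\mathbb V_1$, $\mathbb V_2$. Let
$$
\mathcal H\,\subset\,\Hom(\overline E_2,\overline E_1)
$$
be the subsheaf of homomorphisms that send $\ell_{2,p}$ into $\ell_{1,p}$ for all
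$p\in D$. Near $p$, with $z=z_p$, we write the matrix of a homomorphism in the
frames \eqref{frame} as
$\left(\begin{smallmatrix}a&zb\\ c&d\end{smallmatrix}\right)$. Then $(a,b,c,d)$
trivializes $\mathcal H$ over the disc $|z|<2$. If $\theta_1,\theta_2$ are the
exponents at $p$, the matrix in the flat frames is
\begin{equation}\label{flat}
\begin{pmatrix} z^{-\alpha}a& z^{1-\beta}b\\ z^{\beta}c& z^{\alpha}d\end{pmatrix},
\qquad \alpha=\theta_1-\theta_2,\quad \beta=\theta_1+\theta_2 .
\end{equation}

\begin{lemma}\label{rigid}
The space $H^0(\CP,\mathcal H)$ is spanned by an isomorphism $G$ of determinant
$1$, and $H^1(\CP,\mathcal H)=0$.
\end{lemma}

\begin{proof}
Any two triples of distinct lines in $\C^2$ differ by an element of $\SL$, and an
endomorphism preserving three distinct lines is a scalar. So the first statement
follows from Lemma \ref{trivial}. The second follows because
$\chi(\mathcal H)=4-3=1$.
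\end{proof}

Let $\mathcal W$ be any holomorphic vector bundle on $\CP$, trivialized over each
disc $|z_p|<2$. Denote by $B(\mathcal W)$ the space of continuous sections over
$P$, holomorphic in the interior, whose coordinates on the three boundary circles
have absolutely convergent Fourier series. By the maximum principle it is a
Banach space for the $\ell^1$--norm of the Fourier coefficients. The \emph{polar
part} $\pol(F)$ of $F\in B(\mathcal W)$ is the collection of its coefficients of
negative index. Let $N(\mathcal W)$ be the Banach space of all absolutely summable
collections of this shape.

\begin{lemma}\label{ML}
If $H^1(\CP,\mathcal W)=0$, then $\pol:B(\mathcal W)\longrightarrow N(\mathcal W)$
has kernel $H^0(\CP,\mathcal W)$ and admits a bounded right inverse.
\end{lemma}

\begin{proof}
A section with zero polar part extends over the three discs, and the extension is
holomorphic by Morera's theorem. This identifies the kernel.

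An element of $N(\mathcal W)$ defines holomorphic sections $N_p$ on the annuli
$1<|z_p|<2$. They form a \v Cech cocycle for the covering of $\CP$ by the interior
of $P$ and the discs $|z_p|<2$. Hence there are holomorphic sections $F$ on the
interior of $P$ and $F_p$ on the discs, with $F=N_p+F_p$ on the annuli. Then $F$
lies in $B(\mathcal W)$ and has the given polar part. Finally, a surjection of
Banach spaces with finite dimensional kernel has a bounded right inverse.
\end{proof}

\section{Plumbing and isomonodromy}\label{plumb}

\subsection{Plumbed surfaces}

Fix a pants decomposition of $S$, and let $\mathcal P$ be its set of $3g-3$
curves. The pairs of pants will be indexed by $v$, and their boundary components
by $h$. We write $v(h)$ for the pair of pants bounded by $h$, and $\bar h$ for the
boundary component glued to $h$. Thus a curve $\delta\in\mathcal P$ is a pair
$\{h,\bar h\}$. Identify each pair of pants with a copy $P_v$ of $P$, preserving
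the orientation, so that the gluing maps are $z_{\bar h}=z_h^{-1}$.

Take $s\in\C^{\mathcal P}$ with $\re s_\delta<0$ for all $\delta$. Construct a
compact Riemann surface $X_s$ by joining the $P_v$ with the \emph{necks}
$$
\{\zeta\in\C\mid \re s_\delta\leq\re\zeta\leq 0\}/2\pi i\Z,\qquad
\log z_h=\zeta,\quad \log z_{\bar h}=s_\delta-\zeta .
$$
Collapsing each neck along the segments parallel to $s_\delta$ gives a homotopy
equivalence $X_s\longrightarrow S$, which we use as the marking. On the neck we
have $z_hz_{\bar h}=t_\delta$, where $t_\delta=e^{s_\delta}$. For small $t$ this
is the Kuranishi family of the maximally degenerate stable curve associated with
$\mathcal P$; see \cite[Chapter XI]{ACG}. In particular, when all $\re s_\delta$
are sufficiently negative, the Kodaira--Spencer map
$\C^{\mathcal P}\longrightarrow H^1(X_s,TX_s)$ is an isomorphism.

\subsection{Exponents}

Let $\rho=(\rho_1,\rho_2)$ be a pair of representations $\Pi\longrightarrow\SL$,
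with local systems $\mathbb V_1,\mathbb V_2$. The corresponding flat holomorphic
bundles on a marked Riemann surface are denoted by $E_1,E_2$. We say that $\rho$
is \emph{adapted} to $\mathcal P$ if:
\begin{enumerate}
\item[(a)] $\rho_1$ and $\rho_2$ are irreducible on each pair of pants;
\item[(b)] $\rho_1(\delta)$ is loxodromic and $\tr\rho_2(\delta)\neq\pm2$, for all
$\delta\in\mathcal P$;
\item[(c)] $\tr\rho_1(\delta)\neq\tr\rho_2(\delta)$ for all $\delta\in\mathcal P$.
\end{enumerate}
Condition (a) says that, for each pair of pants, the commutator of two generators
of its fundamental group has trace different from $2$ under both representations.

\begin{lemma}\label{exponents}
Assume {\rm (b)} and {\rm (c)}, and let $\delta\in\mathcal P$. There are
$\theta_1,\theta_2\in\C$, with $e^{2\pi i\theta_j}$ an eigenvalue of
$\rho_j(\delta)$, such that $\alpha=\theta_1-\theta_2$ is not real and
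$\beta=\theta_1+\theta_2$ lies in $w+\R\alpha$ for some $w\in(0,1)$.
\end{lemma}

\begin{proof}
Start with a choice for which $\im\theta_1>0\geq\im\theta_2$, and put
$q=\im\theta_1/\im\alpha\in(0,1]$. The real point of the line $\beta+\R\alpha$ is
$$
w\,=\,2(1-q)\theta_1+2q\,\theta_2 .
$$
If $q=1$, then $w=2\theta_2\notin\Z$ by (b). If $q=1/2$, then
$w=\theta_1+\theta_2\notin\Z$ by (c). Otherwise $2q\notin\Z$, and adding $1$ to
$\theta_2$ changes $w$ by $2q$. So we can always arrange that $w\notin\Z$. Adding
$1$ to both exponents changes $w$ by $2$, while changing the sign of both changes
the sign of $w$. These operations bring $w$ into $(0,1)$.
\end{proof}

\subsection{The matching equations}\label{matching}

In this subsection we assume only (a) and (b). For each $\delta=\{h,\bar h\}$
choose framings $(\be_j,\bff_j)$ of $\mathbb V_j$ at $h$, with exponents
$\theta_j$, for $j=1,2$. At $\bar h$ we use the framings $(\bff_j,-\be_j)$, which
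have the same exponents. Let $\mathcal H_v$ and $G_v$ be the sheaf and the
isomorphism given on $P_v$ by Lemma \ref{rigid}. Put
$$
B=\bigoplus_v B(\mathcal H_v),\qquad N=\bigoplus_v N(\mathcal H_v),\qquad
G=(G_v)\in B,
$$
and let $R:N\longrightarrow B$ be the direct sum of right inverses given by Lemma
\ref{ML}. For $F=(F_v)\in B$, the Fourier coefficients along $h$ are denoted by
$a_{h,k}$, $b_{h,k}$, $c_{h,k}$, $d_{h,k}$. For $F=G$ we have $a_{h,0}=A_h$ and
$d_{h,0}=A_h^{-1}$ with $A_h\in\C^*$, because $\det G_v=1$.

To each $\delta$ we attach the numbers
$$
\tau=e^{\alpha s_\delta},\qquad x=e^{\beta s_\delta},\qquad
y=e^{(1-\beta)s_\delta},\qquad t=xy,
$$
where the index $\delta$ is mostly suppressed. We also introduce auxiliary
parameters $\mu_h\in\C^*$ with $\mu_{\bar h}=\mu_h^{-1}$. Call $F\in B$
\emph{$\mu$--matched} if, for each $h$, there is a continuous section of
$\Hom(E_2,E_1)$ over the neck, holomorphic in its interior, which equals
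$F_{v(h)}$ along $h$ and $\mu_hF_{v(\bar h)}$ along $\bar h$. For $\mu=1$ these
are exactly the holomorphic homomorphisms $E_2\longrightarrow E_1$ over $X_s$.

\begin{lemma}\label{match}
An element $F\in B$ is $\mu$--matched if and only if, for all $h$ and all
$k\geq1$,
\begin{equation}\label{polar}
\begin{aligned}
a_{h,-k}&=\mu_h\,\tau\,t^k\,d_{\bar h,k},\qquad &
b_{h,-k}&=-\mu_h\,x\,t^{k-1}c_{\bar h,k-1},\\
d_{h,-k}&=\mu_h\,\tau^{-1}t^k\,a_{\bar h,k},\qquad &
c_{h,-k}&=-\mu_h\,y\,t^{k-1}b_{\bar h,k-1},
\end{aligned}
\end{equation}
and, for all $h$,
\begin{equation}\label{zero}
a_{h,0}-\mu_h\,\tau\,d_{\bar h,0}\,=\,0 .
\end{equation}
\end{lemma}

\begin{proof}
Passing from the flat frames at $h$ to those at $\bar h$ changes a matrix
$\left(\begin{smallmatrix}m_{11}&m_{12}\\ m_{21}&m_{22}\end{smallmatrix}\right)$
into
$\left(\begin{smallmatrix}m_{22}&-m_{21}\\ -m_{12}&m_{11}\end{smallmatrix}\right)$.
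By \eqref{flat}, the coordinates $(a,b,c,d)$ at $h$ and $(a',b',c',d')$ at
$\bar h$ of a section over the neck are therefore related by
$$
a=\tau d',\qquad d=\tau^{-1}a',\qquad b=-x\,z_h^{-1}c',\qquad c=-y\,z_h^{-1}b' .
$$
Substitute $z_{\bar h}=t/z_h$ and compare the Laurent coefficients of a
$\mu$--matched $F$. The negative powers of $z_h$ give \eqref{polar} for $h$. The
constant terms of the first two identities give \eqref{zero} for $h$ and $\bar h$.
The remaining terms give \eqref{polar} for $\bar h$.

Conversely, these relations show that the Fourier series of $F_{v(h)}$ along $h$,
read as a Laurent series, converges absolutely on $|z_h|=|t|$ to
$\mu_hF_{v(\bar h)}$. It therefore defines the required section over the neck.
\end{proof}

Write \eqref{polar} as $\pol(F)=KF$. The operator $K:B\longrightarrow N$ depends
holomorphically on $(\mu,s)$. If $\mu$ and $\tau$ stay in compact subsets of
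$\C^*$, and all $|x|,|y|$ are less than $1$, then
$$
\|K\|\,\leq\, C\max_\delta\,(|x_\delta|+|y_\delta|).
$$
By Lemmas \ref{rigid} and \ref{ML}, the equation $\pol(F)=KF$ holds if and only
if $F-RKF=(r_vG_v)_v$ for some scalars $r_v$. So when $x$ and $y$ are small, the
solutions of \eqref{polar} are
\begin{equation}\label{solutions}
F\,=\,(1-RK)^{-1}\big((r_vG_v)_v\big),\qquad r_v\in\C .
\end{equation}
The solution $(1-RK)^{-1}G$ will be denoted by $\mathbf F(\mu,s)$. It is
holomorphic in $(\mu,s)$, and it tends to $G$ as $x,y\to0$.

Below, $n$ runs over vectors of positive integers indexed by $\mathcal P$. The
expressions ``$n$ large'' and ``$n\to\infty$'' refer to $\min_\delta n_\delta$.

\begin{lemma}\label{closing}
Suppose that for all large $n$ we are given $s=s(n)$ and $\mu=\mu(n)$ such that:
\begin{enumerate}
\item $\re s_\delta=-\nu_\delta n_\delta+O(1)$, with constants $\nu_\delta>0$;
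\item as $n\to\infty$, we have $\mu\to1$ and $x,y\to0$, while each $\tau_\delta$
has a limit in $\C^*$;
\item $\mathbf F(\mu,s)$ satisfies \eqref{zero}.
\end{enumerate}
Then, for large $n$, constant multiples of the components of $\mathbf F(\mu,s)$
define an isomorphism $E_2\longrightarrow E_1$ of determinant $1$ over
$X_{s(n)}$. These Riemann surfaces are Zariski dense in $\mathcal M_g$.
\end{lemma}

\begin{proof}
By Lemma \ref{match}, $\mathbf F$ is $\mu$--matched. The functions
$\Delta_v=\det\mathbf F_v$ tend uniformly to $1$ on $P_v$. They extend over the
adjacent necks, where $\Delta_{v(h)}=\mu_h^2\Delta_{v(\bar h)}$. By the maximum
principle the extensions also tend uniformly to $1$. So $\log\Delta_v$ is single
valued, and the forms $d\log\Delta_v$ define a holomorphic $1$--form on $X_s$ with
zero periods along $\mathcal P$. The curves of $\mathcal P$ span a Lagrangian
subspace of the homology, so this form vanishes by Riemann's bilinear relations.
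Hence each $\Delta_v$ is a constant. Divide $\mathbf F_v$ by the square root of
$\Delta_v$ close to $1$. The result has determinant $1$ and is $\mu'$--matched,
where $\mu'_h$ is close to $1$ and has square $1$. Thus $\mu'=1$.

Suppose that these surfaces are not Zariski dense. Passing to
$\overline{\mathcal M}_g$, we find a nonzero convergent power series
$\sum_k C_kt^k$ which vanishes at $t(n)$ for all large $n$. The positive weight
vectors whose scalar product with $k$ has a unique minimum on
$\{k\mid C_k\neq0\}$ form a nonempty open cone. This cone contains
$(\nu_\delta m_\delta)_\delta$ for some vector $m$ of positive integers. By (1),
along $n=jm$ with $j\to\infty$ a single nonzero monomial dominates the sum of all
the others. This is a contradiction.
\end{proof}

\subsection{Transversal isomorphisms}

Let $F:E_2\longrightarrow E_1$ be a holomorphic isomorphism of determinant $1$
over a marked Riemann surface $X$. Let $\nabla$ be the flat connection on
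$\Hom(E_2,E_1)$, and let $\ad(E_2)$ be the bundle of trace free endomorphisms. Put
$$
\Theta\,=\,F^{-1}\nabla F\,\in\, H^0(X,\ad(E_2)\otimes K_X).
$$
Deform $X$ to first order by a cocycle $(\xi_{ij})$ of vector fields, keeping both
local systems fixed. Then $F$ extends if and only if $(\nabla_{\xi_{ij}}F)$ is a
coboundary. In other words, the obstruction is the homomorphism
$$
\Theta_*\,:\,H^1(X,TX)\,\longrightarrow\, H^1(X,\ad(E_2)).
$$
We call $F$ \emph{transversal} if $H^0(X,\ad(E_2))=0$ and $\Theta_*$ is injective.
Both spaces then have dimension $3g-3$, and the two isomonodromic families meet
transversally in the deformation space of the pair $(X,E_2)$. By Serre duality,
$\Theta_*$ is injective if and only if the multiplication map
\begin{equation}\label{mult}
H^0(X,\ad(E_2)\otimes K_X)\,\longrightarrow\, H^0(X,K_X^{2}),\qquad
\psi\,\longmapsto\,\tr(\Theta\psi),
\end{equation}
is surjective. For the trivial bundle this form of the transversality condition
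appears in \cite{BD} and, with poles, in \cite{ABDH}.

\begin{proposition}\label{glue}
If $\rho$ is adapted to a pants decomposition, then the marked Riemann surfaces
carrying a transversal isomorphism $E_2\longrightarrow E_1$ are Zariski dense in
$\mathcal M_g$.
\end{proposition}

\begin{proof}
Use the exponents of Lemma \ref{exponents}. For $\delta=\{h,\bar h\}$, fix a
logarithm $\kappa_\delta$ of $A_hA_{\bar h}$. Since $\alpha_\delta$ is not real,
there is a sign $\epsilon_\delta$ such that
$\nu_\delta:=-\re(2\pi i\epsilon_\delta/\alpha_\delta)$ is positive. Put
$$
s_\delta\,=\,\frac{\kappa_\delta+\eta_\delta+2\pi i\,\epsilon_\delta n_\delta}
{\alpha_\delta},\qquad |\eta_\delta|<1 .
$$
Then $\tau=A_hA_{\bar h}\,e^{\eta_\delta}$ and
$\re s_\delta=-\nu_\delta n_\delta+O(1)$. As $\beta\in w+\R\alpha$ and
$\re(\alpha s_\delta)$ is bounded, we have
$$
\log|x|=w\re s_\delta+O(1),\qquad \log|y|=(1-w)\re s_\delta+O(1).
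$$
Since $0<w<1$, both $x$ and $y$ tend to $0$ as $n\to\infty$, uniformly in $\eta$.

Let $\Psi^{(n)}_h(\mu,\eta)$ be the left hand side of \eqref{zero} for
$\mathbf F(\mu,s)$. These are $6g-6$ holomorphic functions of $6g-6$ variables,
defined on a fixed neighborhood of $(\mu,\eta)=(1,0)$. As $n\to\infty$, the two
functions attached to $\delta$ converge uniformly to
$$
A_h\,(1-\mu_h\,e^{\eta_\delta})\qquad\text{and}\qquad
A_{\bar h}\,(1-\mu_h^{-1}e^{\eta_\delta}).
$$
The limit map has a zero with invertible differential at $(1,0)$. By the Cauchy
estimates and the inverse function theorem, $\Psi^{(n)}$ has, for large $n$, a
zero with invertible differential, and this zero tends to $(1,0)$. Lemma
\ref{closing} now gives isomorphisms $F$ over a Zariski dense set of surfaces
$X=X_{s(n)}$. We show that they are transversal for large $n$.

A holomorphic homomorphism $E_2\longrightarrow E_1$ over $X$ is an element
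\eqref{solutions}, with $\mu=1$, which satisfies \eqref{zero}. This is a linear
system in the $r_v$. As $n\to\infty$ it converges to the system
$A_h(r_{v(h)}-r_{v(\bar h)})=0$, whose solution space is a line because $S$ is
connected. So $\dim H^0(X,\Hom(E_2,E_1))\leq 1$ for large $n$, and hence
$H^0(X,\ad(E_2))=0$.

Now take a class in the kernel of $\Theta_*$. It is the Kodaira--Spencer class of
a vector $\dot s\in\C^{\mathcal P}$, and $F$ extends over the surface plumbed with
parameter $s+\varepsilon\dot s$, where $\varepsilon^2=0$. The pieces $P_v$ and
their local systems are constant in this family. So the extension is a
$\C[\varepsilon]$--valued solution of \eqref{polar} and \eqref{zero} with $\mu=1$.
It has the form \eqref{solutions}, where the $r_v\in\C[\varepsilon]$ reduce to the
nonzero constants of Lemma \ref{closing}. Divide its $v$--th component by $r_v$.
The result is $\mathbf F(\widetilde\mu,s+\varepsilon\dot s)$, with
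$\widetilde\mu_h=r_{v(\bar h)}/r_{v(h)}$, and it satisfies \eqref{zero}. We have
obtained a $\C[\varepsilon]$--valued zero of $\Psi^{(n)}$ which reduces to the
zero found above. The differential there is invertible, so $\dot s=0$.
\end{proof}

\section{Pairs of non-elementary representations}\label{pairs}

\subsection{Dehn twists}

Let $\mathcal A$ be the group of automorphisms of $\Pi$ induced by orientation
preserving homeomorphisms of $S$. Replacing $\rho$ by
$\rho\circ\phi=(\rho_1\circ\phi,\rho_2\circ\phi)$, with $\phi\in\mathcal A$, only
changes the markings in Theorem \ref{thmA}. We use this freedom to make $\rho$
adapted. The starting point is the following result.

\begin{theorem}[{\cite[Part A]{GKM}, \cite{LF}}]\label{GKM}
For every non-elementary $\sigma:\Pi\longrightarrow\SL$ there is a pants
decomposition of $S$ such that $\sigma$ maps the fundamental group of each pair of
pants isomorphically onto a Schottky group. In particular, all nontrivial elements
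of these subgroups have loxodromic image.
\end{theorem}

For representations into $\mathrm{PSL}(2,\C)$, Le Fils \cite{LF} showed that the
statement in \cite{GKM} has exactly one family of exceptions, the pentagon
representations in genus two. These do not lift to $\SL$, so they do not occur
here.

Fix a hyperbolic metric on $S$. Let $\mathcal Q$ be a nonempty union of disjoint
simple closed geodesics, and let $T\in\mathcal A$ represent the product of the
left Dehn twists along its components.

\begin{lemma}\label{twist}
Let $\sigma:\Pi\longrightarrow\SL$ be injective on the fundamental group of each
component of $S\setminus\mathcal Q$, with trace different from $\pm2$ on each
component of $\mathcal Q$. Suppose that the geodesic of $\gamma\in\Pi$ crosses
$\mathcal Q$ exactly $m\geq1$ times. Let $\lambda_i^{\pm1}$ be the eigenvalues of
$\sigma$ on the $i$--th curve crossed. Then
$$
\tr\sigma(T^n\gamma)\,=\,\sum_{\epsilon\in\{\pm1\}^m}C_\epsilon\,
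(\lambda_1^{\epsilon_1}\cdots\lambda_m^{\epsilon_m})^n,\qquad n\in\Z,
$$
where all the constants $C_\epsilon$ are nonzero.
\end{lemma}

\begin{proof}
In the universal cover, the axis of $\gamma$ crosses successive lifts
$L_1,L_2,\ldots$ of components of $\mathcal Q$, with $L_{m+1}=\gamma L_1$. Let
$g_i$ be the generator of the stabilizer of $L_i$ which translates towards the
left of the axis. Then $g_{m+1}=\gamma g_1\gamma^{-1}$, and $T^n\gamma$ is
conjugate to $g_1^n\cdots g_m^n\gamma$. The elements $g_i$ and $g_{i+1}$ do not
commute, and both preserve the complementary region adjacent to $L_i$ and
$L_{i+1}$. So their images generate a free group of rank two, and have no common
eigenvector.

Expanding each $\sigma(g_i)^n$ in its two spectral projectors gives the formula,
with $C_\epsilon=\tr(p_1\cdots p_m\,\sigma(\gamma))$. Here $p_i=v_i\otimes l_i$,
and both $\C v_i$ and $\ker l_i$ are eigenlines of $\sigma(g_i)$. Hence
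$$
C_\epsilon\,=\,l_1(v_2)\cdots l_{m-1}(v_m)\;l_m(\sigma(\gamma)v_1).
$$
No factor vanishes, since $\sigma(\gamma)v_1$ is an eigenvector of
$\sigma(g_{m+1})$.
\end{proof}

\begin{lemma}\label{lox}
Let $\sigma$ be non-elementary, and let $T$ be the product of the twists along a
decomposition given by Theorem \ref{GKM}. For every $\gamma\neq1$, the element
$\sigma(T^n\gamma)$ is loxodromic for all large $n$.
\end{lemma}

\begin{proof}
If $\gamma$ crosses the decomposition, take all $|\lambda_i|>1$ in Lemma
\ref{twist}. One term dominates, so the trace tends to infinity. Otherwise
$T^n\gamma$ is conjugate to a nontrivial element of the fundamental group of a
pair of pants.
\end{proof}

The group $\mathcal A$ acts by automorphisms on the affine variety
$\Hom(\Pi,\SL)^2$. Let $\rho$ be a pair of non-elementary representations. Among
the Zariski closures of the orbits of $\rho$ under finite index subgroups of
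$\mathcal A$, choose a minimal one:
\begin{equation}\label{Z}
Z\,=\,\overline{\{\rho\circ\phi\mid\phi\in H\}} .
\end{equation}
A finite index subgroup of $H$ preserves each irreducible component of $Z$, so
$Z$ is irreducible by minimality. Fix $e\geq1$ such that $\phi^e\in H$ for all
$\phi\in\mathcal A$. By Lemma \ref{lox},
\begin{equation}\label{generic}
(\tr\sigma_j(\gamma))^2-4\ \text{ does not vanish identically on } Z,
\quad\text{for } \gamma\neq1 \text{ and } j=1,2 .
\end{equation}

\subsection{The main theorem}

We say that $\rho_1$ and $\rho_2$ are \emph{projectively conjugate} if $\rho_2$ is
conjugate to $\chi\rho_1$ for some character $\chi:\Pi\longrightarrow\{\pm1\}$.

\begin{theorem}\label{main}
Let $\rho_1,\rho_2:\Pi\longrightarrow\SL$ be non-elementary. The marked Riemann
surfaces on which $E_1$ and $E_2$ are isomorphic are Zariski dense in
$\mathcal M_g$. If $\rho_1$ and $\rho_2$ are not projectively conjugate, the same
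holds for the surfaces carrying a transversal isomorphism.
\end{theorem}

\begin{proof}
Suppose first that $\rho_2$ is conjugate to $\chi\rho_1$. If $\chi$ is trivial
there is nothing to prove, and otherwise Lemma \ref{sign} below applies.

Now assume that $\rho_1$ and $\rho_2$ are not projectively conjugate. Fix a pants
decomposition $\mathcal P$. For each pair of pants $v$, let $\gamma_v$ be the
commutator of two generators of its fundamental group. Consider the regular
function
$$
\Phi(\sigma_1,\sigma_2)=\prod_{v,\,j}\big(\tr\sigma_j(\gamma_v)-2\big)
\prod_{\delta\in\mathcal P}\big((\tr\sigma_2(\delta))^2-4\big)
\big(\tr\sigma_1(\delta)-\tr\sigma_2(\delta)\big).
$$
By \eqref{generic} and Lemma \ref{separate} below, no factor vanishes identically
on the irreducible variety $Z$. So there is $\phi\in H$ such that
$\rho'=\rho\circ\phi$ satisfies $\Phi(\rho')\neq0$.

Let $T$ be as in Lemma \ref{lox} for $\rho'_1$. Choose $n_0$ such that
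$\rho'_1(T^n\delta)$ is loxodromic for all $\delta\in\mathcal P$ and $n\geq n_0$.
Let $Y$ be the Zariski closure of $\{\rho'\circ T^n\mid n\geq n_0\}$. The closed
sets $Y\circ T^k$ decrease with $k$, so they stabilize, and hence $Y\circ T=Y$. It
follows that $\rho'\in Y$. Therefore $\Phi(\rho'\circ T^n)\neq0$ for some
$n\geq n_0$. The pair $\rho'\circ T^n$ is adapted to $\mathcal P$, and Proposition
\ref{glue} finishes the proof.
\end{proof}

It remains to prove the two lemmas. The first is a rigidity statement for traces
of simple curves. Arguments of this kind are used for Kleinian surface groups in
\cite{BC}. The facts about intersection numbers that we need can be found in
\cite{FM}, and those about trace identities in \cite{Go}.

\begin{lemma}\label{separate}
Let $Z$ be as in \eqref{Z}, and let $\gamma$ be an essential simple closed curve.
If $\tr\sigma_1(\gamma)=\tr\sigma_2(\gamma)$ identically on $Z$, then $\rho_1$ and
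$\rho_2$ are projectively conjugate.
\end{lemma}

\begin{proof}
Since $Z$ is irreducible and $\overline{\mathbb Q}$ is countable, there is a point
$\sigma\in Z$ with the following property: every polynomial relation among traces,
with coefficients in $\overline{\mathbb Q}$, which holds at $\sigma$ holds on all
of $Z$. Such a relation then holds at $\rho$, and at $\sigma\circ\phi$ for all
$\phi\in H$. By \eqref{generic}, both $\sigma_j$ are injective, and no eigenvalue
of the image of a nontrivial element is a root of unity. In particular no trace is
zero.

Let $\delta$ and $\gamma'$ be essential simple curves with intersection number
$m$, and let $\lambda_j$ be an eigenvalue of $\sigma_j(\delta)$. By Lemma
\ref{twist},
\begin{equation}\label{laurent}
\tr\sigma_j(T_\delta^n\gamma')\,=\,f_j(\lambda_j^n),
\end{equation}
where $f_j$ is a Laurent polynomial whose extreme nonzero terms have degrees
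$\pm m$. This also holds, trivially, when $m=0$.

\emph{Step 1. For every $\delta$, the eigenvalues can be chosen so that
$\lambda_2/\lambda_1$ is a root of unity.} Twisting $\gamma$ many times along a
curve that crosses both $\gamma$ and $\delta$, we find $\gamma'$ in the $H$--orbit
of $\gamma$ with $m\geq1$. By hypothesis,
$f_1(\lambda_1^{en})=f_2(\lambda_2^{en})$ for all $n$. Distinct exponential
sequences are linearly independent. Hence $\lambda_1^{em}=\lambda_2^{ek}$ and
$\lambda_2^{em}=\lambda_1^{el}$ for some integers $k,l$ with $|k|,|l|\leq m$. This
forces $kl=m^2$, so $k=\pm m$.

\emph{Step 2. If $a$ is simple and nonseparating, then
$\tr\sigma_2(a)=\pm\tr\sigma_1(a)$.} Put $t_j=\tr\sigma_j(a)$. By Step 1, we have
$t_1=\lambda+\lambda^{-1}$ and $t_2=\zeta\lambda+\zeta^{-1}\lambda^{-1}$ for a
root of unity $\zeta$. Suppose that $\zeta\neq\pm1$. Then
\begin{equation}\label{conic}
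L\cdot(t_1-L)=1,\qquad\text{where}\quad
L=\frac{t_2-\zeta^{-1}t_1}{\zeta-\zeta^{-1}} .
\end{equation}
Let $b$ be a simple loop crossing $a$ once. By the choice of $\sigma$, the relation
\eqref{conic} also holds for the traces of $ab^n$ when $e$ divides $n$. By Step 1,
for sufficiently divisible $n$ the matrices $\sigma_1(b^n)$ and $\sigma_2(b^n)$
have the same eigenvalues $z^{\pm1}$. Then $\tr\sigma_j(ab^n)=p_jz+q_jz^{-1}$,
where $p_j,q_j$ are the diagonal entries of $\sigma_j(a)$ in an eigenbasis of
$\sigma_j(b)$. So $L$ and $t_1-L$ are linear combinations of $z$ and $z^{-1}$
whose product is $1$ for infinitely many $z$. They are therefore mutually inverse
monomials, and $p_1q_1=1$. Thus $\sigma_1(a)$ is triangular in an eigenbasis of
$\sigma_1(b)$. This is impossible, since $\sigma_1$ is injective and $a,b$
generate a free group of rank two.

\emph{Step 3. Conclusion.} View $S$ as a regular $4g$--gon with opposite sides
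identified. The segments joining the midpoints of opposite sides give generators
$x_1,\ldots,x_{2g}$ of $\Pi$, based at the center. Orient and number them so that
they point towards $2g$ consecutive sides. They form a basis of $H_1(S,\Z)$, so by
Step 2 there is a character $\chi:\Pi\longrightarrow\{\pm1\}$ such that
$\sigma_2'=\chi\sigma_2$ and $\sigma_1$ have the same trace on each $x_i$.

For $i\neq j$ the curves $x_ix_j^{\pm1}$ are simple and nonseparating. In the
identity
$$
\tr(x_ix_j)+\tr(x_ix_j^{-1})\,=\,\tr(x_i)\tr(x_j),
$$
passing from $\sigma_1$ to $\sigma'_2$ preserves the right hand side and changes
each term on the left at most by a sign. All three terms are nonzero, so no sign
changes.

For $i<j<k$, the curves $\delta=x_ix_j^{-1}x_k$ and $\delta'=x_kx_j^{-1}x_i$ are
the boundary components of a regular neighborhood of $x_i\cup x_j\cup x_k$. So
they are simple and nonseparating. Their traces are the two roots of a quadratic
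polynomial determined by the traces of $x_i$, $x_j^{-1}$, $x_k$ and of their
pairwise products. Suppose that $\tr\sigma_2'(\delta)\neq\tr\sigma_1(\delta)$.
Then $\tr\sigma_2'(\delta)$ equals $\tr\sigma_1(\delta')$, and by Step 2 it also
equals $-\tr\sigma_1(\delta)$. Hence
$$
\tr\sigma_1(\delta)+\tr\sigma_1(\delta')\,=\,0 .
$$
This relation persists under $e$--th powers of Dehn twists. Comparing degrees in
\eqref{laurent}, we see that $\delta$ and $\delta'$ have the same intersection
number with every simple curve. So they are isotopic, and
$\tr\sigma_1(\delta)=0$, which is a contradiction.

The traces of $x_i$, $x_ix_j$ and $x_ix_j^{-1}x_k$, for $i<j<k$, determine an
$\SL$--character. Hence $\tr\sigma_2=\chi\tr\sigma_1$ on $\Pi$. By the choice of
$\sigma$ we get $\tr\rho_2=\chi\tr\rho_1$. As these representations are
irreducible, $\rho_2$ is conjugate to $\chi\rho_1$.
\end{proof}

A pair $(\rho_1,\chi\rho_1)$ is never adapted, because $\chi$ is trivial on some
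boundary component of every pair of pants. In this case some of the matching
equations turn out to be redundant.

\begin{lemma}\label{sign}
Let $\rho_1$ be non-elementary, let $\chi:\Pi\longrightarrow\{\pm1\}$ be
nontrivial, and put $\rho_2=\chi\rho_1$. The marked Riemann surfaces on which
$E_1$ and $E_2$ are isomorphic are Zariski dense in $\mathcal M_g$.
\end{lemma}

\begin{proof}
Call a curve even or odd according to whether $\chi$ is $1$ or $-1$ on it. Take a
pants decomposition whose dual graph has a cycle through all its vertices, and a
closed curve running once around this cycle. The intersection number with this
curve, modulo $2$, is a character for which each pair of pants has exactly one
even boundary component. Since $\mathcal A$ acts transitively on the nontrivial
characters, there is a decomposition $\mathcal P$ with this property for $\chi$.
Replace $\rho$ by $\rho\circ T^n$, where $T$ is as in Lemma \ref{lox} and $n$ is
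large and even. This preserves $\chi$ and ensures conditions (a) and (b). So
Section \ref{matching} applies.

For each $\delta$, choose a framing $(\be_1,\bff_1)$ of $\mathbb V_1$. Its exponent
$\theta_1$ is not real. Let $\iota$ be a local flat section, of square $1$, of the
rank one local system $\chi$. Frame $\mathbb V_2=\mathbb V_1\otimes\chi$ as
follows.
\begin{itemize}
\item If $\delta$ is even, take $(\be_1\iota,\,\bff_1\iota)$ and
$\theta_2=\theta_1$. Then $\alpha=0$, so $\tau=1$, and $\beta\notin\R$. Choose
$\omega_\delta$ with $\re(\beta\omega_\delta)=\re((1-\beta)\omega_\delta)=-1$, and
put $s_\delta=n_\delta\omega_\delta$.

\item If $\delta$ is odd, take $(\bff_1\iota,\,-\be_1\iota)$ and
$\theta_2=\frac12-\theta_1$. Then $\alpha\notin\R$ and $\beta=\frac12$, so $x=y$.
We take $s_\delta$ as in the proof of Proposition \ref{glue}, depending on
$n_\delta$ and $\eta_\delta$.
\end{itemize}
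In both cases $x,y\to0$ as $n\to\infty$.

The trace of a homomorphism $E_2\longrightarrow E_1$ is a section of
$\chi\otimes\mathcal O$. By \eqref{flat}, it equals $(a+d)\,\iota$ near an even
boundary component and $(c-b)\,z^{1/2}\iota$ near an odd one. Extend
$\chi\otimes\mathcal O$ from $P_v$ to a line bundle $\mathcal L_v$ on $\CP$, using
the frames $\iota$ and $z^{1/2}\iota$. Its square has degree $-2$, so
$\mathcal L_v\cong\mathcal O(-1)$, and the trace maps $\mathcal H_v$ to
$\mathcal L_v$.

It follows that $\tr G_v=0$. Thus $A_h+A_h^{-1}=0$ for even $h$, that is,
$A_h=\pm i$. The even curves form a perfect matching of the pairs of pants. So we
can choose the signs of the $G_v$ in such a way that $A_hA_{\bar h}=1$ for every
even curve.

We claim that $\mathbf F=\mathbf F(\mu,s)$ has zero trace for large $n$. Indeed,
\eqref{polar} gives
$$
(a+d)_{h,-k}=\mu_h\,t^k\,(a+d)_{\bar h,k},\qquad
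(c-b)_{h,-k}=\mu_h\,x\,t^{k-1}(c-b)_{\bar h,k-1}
$$
for even and for odd $h$ respectively. Hence
$\|\pol(\tr\mathbf F)\|\leq o(1)\|\tr\mathbf F\|$. By Lemma \ref{ML}, the map
$\pol$ is an isomorphism on $B(\mathcal L_v)$, and the claim follows.

Consequently $a=-d$ along the even boundary components, and for an even curve the
equations \eqref{zero} for $h$ and $\bar h$ are equivalent. Keep one of them. We
now have one equation and one unknown $\mu_h$ for each even curve, and two
equations and two unknowns $\mu_h,\eta_\delta$ for each odd curve. As
$n\to\infty$, the former converge to $A_h(1-\mu_h)=0$, and the latter converge to
the same equations as in the proof of Proposition \ref{glue}. The limit system has
a zero with invertible differential at $(\mu,\eta)=(1,0)$. So for large $n$ there
are solutions tending to this point, and Lemma \ref{closing} applies.
\end{proof}

\section{Curves in Ghys manifolds}\label{ghys}

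Let $M=M(u,\Gamma)$. Since $\SL$ is $2$--connected, we have $\pi_1(M)=\Gamma$ and
$\pi_2(M)=0$. Over a marked Riemann surface $X$, an isomorphism
$E_2\longrightarrow E_1$ of determinant $1$ is the same as a holomorphic map
\begin{equation}\label{equivariant}
F:\widetilde X\longrightarrow\SL,\qquad
F(\gamma z)=\rho_1(\gamma)\,F(z)\,\rho_2(\gamma)^{-1}\quad(\gamma\in\Pi).
\end{equation}
Any isomorphism has constant determinant, so it can be rescaled to this form. If
$\rho_1$ takes values in $\Gamma$ and $\rho_2=u\circ\rho_1$, then $F$ descends to
a holomorphic map $f:X\longrightarrow M$ which induces $\rho_1$. In this situation
$f^*TM=\ad(E_2)$ and $df=\Theta$.

\begin{proof}[Proof of Theorem \ref{thmB}]
By Selberg's lemma, $\Gamma$ has a torsion free subgroup $\Gamma_0$ of finite
index. As $\Gamma_0$ is cocompact, all its nontrivial elements are loxodromic. For
a loxodromic $\gamma\in\Gamma$ we have
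\begin{equation}\label{free}
\tr\gamma\,\neq\,\tr u(\gamma).
\end{equation}
Otherwise $\gamma=A\,u(\gamma)A^{-1}$ for some $A\in\SL$, and $A$ would be a fixed
point of $\gamma$ for the action \eqref{action}.

Write $S$ as the double of a sphere $\Sigma$ with $g+1$ holes, and let
$r:\Pi\longrightarrow\pi_1(\Sigma)$ be induced by the folding map. Double a pants
decomposition of $\Sigma$ to get a decomposition $\mathcal P$ of $S$. Then $r$ is
injective on the fundamental group of each pair of pants. So the images under $r$
of the curves of $\mathcal P$, and of the commutators $\gamma_v$ of generators of
these groups, form a finite set $W$ of nontrivial elements of the free group
$\pi_1(\Sigma)$.

\emph{Proof of (1).} The homomorphisms $\pi_1(\Sigma)\longrightarrow\SL$ with
trace different from $\pm2$ on $W$ form a Zariski open subset of $\SL^g$. It is
nonempty, because it contains the Schottky representations. Since $u(\Gamma_0)$ is
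Zariski dense, there is $j:\pi_1(\Sigma)\longrightarrow\Gamma_0$ such that
$u\circ j$ lies in this subset. The elements of $j(W)$ are then nontrivial, hence
loxodromic. Together with \eqref{free}, this shows that
$(j\circ r,\ u\circ j\circ r)$ is adapted to $\mathcal P$. Proposition \ref{glue}
gives transversal isomorphisms, and hence maps $f:X\longrightarrow M$, for a
Zariski dense set of $X\in\mathcal M_g$.

The map \eqref{mult} is surjective and $K_X^2$ has no base point, so $\Theta$
vanishes nowhere. Thus $f$ is an immersion. For its normal bundle $N_f$ we have
the exact sequence
$$
H^0(X,\ad(E_2))\longrightarrow H^0(X,N_f)\longrightarrow H^1(X,TX)
\stackrel{\Theta_*}{\longrightarrow}H^1(X,\ad(E_2)),
$$
so transversality gives $H^0(X,N_f)=0$. Finally, $X$ is an unramified covering of
the normalization of $f(X)$. The curves of genus $g$ which are unramified
coverings of degree at least two lie in a proper subvariety of $\mathcal M_g$.
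After discarding them we still have a Zariski dense set, on which $f$ is
generically injective.

\emph{Proof of (2).} Here $u(\Gamma)$ is virtually solvable, while $\Gamma_0$ is
not. So $\Gamma_0\cap\ker u$ contains two elements $A,B$ which do not commute. The
elements $A$, $B$, $AB$ and $[A,B]$ are then loxodromic. Take $g=2$, so that
$\Sigma$ is a pair of pants, with boundary loops $a$, $b$ and $(ab)^{-1}$. Define
$$
j(a)=A,\quad j(b)=B,\qquad
q(a)=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\quad
q(b)=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$
The representation $q$ is irreducible, its image has order $8$, and its trace on
the three boundary loops is $0$. Hence $(\rho_1,\rho_2)=(j\circ r,\ q\circ r)$ is
adapted to $\mathcal P$. Proposition \ref{glue} gives a map $F$ as in
\eqref{equivariant}, for some $X$ of genus $2$.

Let $X'$ be the covering of $X$ defined by $\ker\rho_2$. It has genus $9$. Since
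$u\circ\rho_1$ is trivial, for each $C\in\SL$ the map $z\longmapsto F(z)\,C$
descends to a holomorphic map $X'\longrightarrow M$. By the choice of $C$, its
image can be made to contain any given point. The image of $\pi_1(X')$ in $\Gamma$
contains $A^4$ and $B^4$. These do not commute, because $A$ and $B$ are loxodromic
with no common eigenvector. So the map is nonconstant, and the normalization of
its image has nonabelian fundamental group. The genus of this normalization is
therefore between $2$ and $9$.

\emph{Proof of (3).} Apply Theorem \ref{main} to the pair $(f_*,\ u\circ f_*)$.
For infinitely many non-isomorphic complex structures we get a holomorphic map to
$M$ which induces $f_*$. It is homotopic to $f$ because $\pi_2(M)=0$.

In each of the cases (1) and (2) there are infinitely many distinct image curves,
which proves the first assertion of the theorem.
\end{proof}

\end{document}
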